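\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\mcl}{\mathcal}
\newcommand{\op}{\operatorname}

\title{Isometric bending of Brownian motion, SLE$_6$\\ and the percolation backbone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a Brownian motion in dimension two or three, run for unit time. We couple $B$ with a different Brownian motion which is the image of $B$ under a $C^{1,\alpha}$ diffeomorphism whose derivative is a rotation at every point of the path. We do the same for chordal SLE$_6$ and for the continuum backbone of critical planar percolation. Hence none of these objects is determined by its intrinsic geometry. We also show that a Brownian motion in $\R^d$, run for infinite time, is determined up to isometry by its self-intersection times if and only if $d\le 2$. The main step is a Mermin--Wagner argument, carried out after conditioning on noisy measurements of the path at all scales.
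\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec-intro}

A random fractal in $\R^d$ has an \textbf{intrinsic geometry}. Informally, this is everything that can be measured inside the fractal with arbitrarily short rulers. For a curve it includes the self-intersections, the natural time parametrization, and the Minkowski contents of all subsets. For a critical percolation cluster it also includes the chemical distance, whose continuum version was constructed in~\cite{amy,my}. A basic question is whether the intrinsic geometry determines how the fractal sits in space.

For objects which fill the plane there are several positive answers. The Brownian map determines its conformal embedding~\cite{lqg-tbm3}. A space-filling Schramm--Loewner evolution (SLE) is determined by its quantum boundary length process~\cite{dms}, and Holden and Sun~\cite{holden-sun} proved that it is also determined, up to rotation, by its Euclidean boundary length process. We know of no earlier answer for a Brownian path, an SLE curve with double points that is not space-filling, or a percolation cluster. Conformal invariance does not settle the question, since a conformal map changes lengths unless it is a rigid motion.

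In this paper we give a negative answer for Brownian motion, SLE$_6$, and the percolation backbone. Rather than treating intrinsic quantities one at a time, we construct deformations which preserve all of them.

\begin{defn}
Let $A\subset\R^d$ be closed and let $\alpha\in(0,1)$. A \textbf{$C^{1,\alpha}$ bending of $A$} is a $C^{1,\alpha}$ diffeomorphism $F$ of $\R^d$, equal to the identity outside a bounded set, such that $DF(x)\in SO(d)$ for every $x\in A$.
\end{defn}

A time $t$ is a \textbf{cut time} of a curve $X$ if $X_u\ne X_v$ whenever $u\le t\le v$ and $u<v$. Burdzy~\cite{burdzy} proved that planar Brownian motion has cut times. Following~\cite{virag}, a \textbf{bead} of $X$ is the image of a maximal open interval which contains no cut time. A rigid motion is an orientation-preserving isometry. Our main result is as follows.

\begin{thm}\label{thm-bm}
Let $d=2$ and $\alpha\in(0,3/4)$, or let $d=3$ and $\alpha\in(0,1)$. There is a coupling of two standard Brownian motions $B,B':[0,1]\to\R^d$ for which the following holds a.s.
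\begin{enumerate}[$(i)$]
\item $B'=F\circ B$, where $F$ is a $C^{1,\alpha}$ bending of the range of $B$ which acts on each bead as a rigid motion.
\item $B'\ne B$, but $B'$ and $B$ agree on an initial time interval. In particular, no isometry takes $B$ to $B'$.
\end{enumerate}
For $d=3$ the same is true with $[0,\infty)$ in place of $[0,1]$.
\end{thm}

The exponent $3/4$ cannot be increased (Remark~\ref{rem-sharp}). The path $B'$ is obtained by turning $B$ gradually along a Cantor set of cut times. The closest earlier result we know is due to Beffara~\cite{beffara}, who found cut points around which half of a planar Brownian path can be rotated without meeting the other half. That result does not concern the law of the rotated path. The law is the difficulty here, because the places where one may turn depend on the past and the future at every scale.

Theorem~\ref{thm-bm} supplies the main case of the following classification.

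\begin{thm}\label{thm-intersections}
Let $B:[0,\infty)\to\R^d$ be a standard Brownian motion. The set $\Sigma=\{(s,t):B_s=B_t\}$ a.s.\ determines $B$ up to an orthogonal transformation if and only if $d\le2$.
\end{thm}

So a planar Brownian path of infinite duration is determined by its self-intersections, while a path of finite duration is not.

We now turn to percolation in the upper half-plane $\HH$. The two interfaces which bound an open cluster conditioned to join $0$ to $\infty$ have the following continuum description. The left one, $\eta_1$, is an SLE$_6(2)$ with force point $0^+$. Given $\eta_1$, the right one, $\eta_2$, is an SLE$_6$ in the component of $\HH\setminus\eta_1$ adjacent to $(0,\infty)$. The right outer boundary of $\eta_1$ and the left outer boundary of $\eta_2$ are the leftmost and rightmost open crossings. Let $K$ be the closed region between these two crossings. We call the components of its interior \textbf{pockets}, and we let $\Gamma$ consist of a conditionally independent conformal loop ensemble CLE$_6$~\cite{shef-cle} in each pocket. We take $(K,\Gamma)$ as the definition of the \textbf{filled backbone}.

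\begin{thm}\label{thm-perc}
Let $\alpha\in(0,3/4)$.
\begin{enumerate}[$(i)$]
\item There is a coupling of two chordal SLE$_6$ curves $\eta,\eta'$ in $\HH$ such that a.s.\ their ranges differ and $\eta'=F\circ\eta$ for a $C^{1,\alpha}$ bending $F$ of the range of $\eta$.
\item There is a coupling of two filled backbones $(K,\Gamma)$ and $(K',\Gamma')$ such that a.s.\ $K'\ne K$ and $(K',\Gamma')=(F(K),F(\Gamma))$ for a $C^{1,\alpha}$ bending $F$ of $K$.
\end{enumerate}
In both cases $F$ is the identity outside a compact subset of $\HH$.
\end{thm}

A bending of $A$ changes the volume of the $\ep$-neighborhood of a subset of $A$ by a factor $1+o(1)$, uniformly in the subset (Lemma~\ref{lem-volume}). Hence $\eta'(t)=F(\eta(t))$ in the natural parametrization~\cite{lawler-rezaei}, and corresponding pieces of boundary of $\eta$ and $\eta'$ have the same Minkowski content. Likewise, let $d_\ep(x,y)$ be the infimum of the area of the $\ep$-neighborhood of a path in $K$ from $x$ to $y$ which does not cross $\Gamma$. This is an approximation of the chemical distance of the kind used in~\cite{amy,my}. The map $F$ is an isometry for any metric which is a limit in probability of deterministic multiples of $d_\ep$. So such a metric does not determine $K$.

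Our proof compares a configuration with two opposite deformations of it, as in Pfister's proof~\cite{pfister} of the Mermin--Wagner theorem. The requirement that the path avoid itself plays the role of a hard-core interaction. Richthammer~\cite{richthammer} and Mi\l o\'s and Peled~\cite{milos-peled} handle such interactions by estimating the Jacobian of a configuration-dependent deformation. We instead condition on Gaussian measurements of the path, after which the deformation is deterministic. Conditioning of this type is familiar from stochastic localization~\cite{elalaoui-montanari}. For a different approach to anticipating rotations of Brownian motion, see~\cite{ustunel-zakai}.

\begin{remark}
Theorem~\ref{thm-perc} relies on the relation between SLE$_6$ and Brownian motion, and we do not treat other values of $\kappa\in(4,8)$. We also do not treat the whole percolation cluster, which includes dangling ends outside $K$.
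\end{remark}

\section{Preliminaries}
\label{sec-prelim}

Except in Section~\ref{sec-intersections}, we assume $d\in\{2,3\}$. Dimension means Hausdorff dimension.

\subsection{Cut times of Brownian motion}

We call $t$ a \textbf{weak cut time} of $X$ if $X_u\ne X_v$ whenever $u<t<v$.

\begin{thm}[\cite{lawler-cut,lsw-plane,burdzy-lawler}]\label{thm-lawler}
There is an exponent $\xi$, equal to $5/4$ for $d=2$ and lying in $(0,1)$ for $d=3$, with the following properties.
\begin{enumerate}[$(i)$]
\item Two independent Brownian motions started within distance $r$ of each other and run for unit time have disjoint ranges with probability at most $r^{\xi+o(1)}$ as $r\to0$.
\item The weak cut times of a Brownian motion on $[0,1]$ a.s.\ have dimension $\beta:=1-\xi/2$.
\end{enumerate}
\end{thm}

The condition on $\alpha$ in Theorem~\ref{thm-bm} is thus $\alpha<\min\{1,2\beta\}$. We also need the following standard estimate (cf.~\cite{lawler-cut}), whose proof we recall.

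\begin{lem}\label{lem-hit}
For each $m>0$ there is a $c>0$ such that the following holds for all small $\rho$. With probability at least $1-\rho^m$, a Brownian motion $X$ has this property: an independent Brownian motion started at any point within distance $\rho$ of $X[0,1]$ and run for unit time avoids $X[0,2]$ with probability at most $\rho^c$.
\end{lem}
\begin{proof}
Fix $u\in[0,1]$. Let $r_j=2^j\rho$ and $n=\lfloor\frac12\log_2\rho^{-1}\rfloor$, and consider spheres centered at $X_u$. For $3\le j\le n$, let $X^j$ be the part of $X|_{[u,\infty)}$ between its first visits to the spheres of radii $r_j$ and $r_{j+1}$. Call $j$ good if a Brownian motion started anywhere in the closed ball of radius $r_{j-1}$ hits $X^j$ before reaching radius $r_{j+2}$ with probability at least $p$.

These events are independent and have the same probability. This probability tends to $1$ as $p\to0$, by Harnack's inequality and the non-polarity of Brownian paths. So for small $p$, at least half of the indices are good except with probability $\rho^{m+5}$. Take a union bound over $u$ in a grid of mesh $\rho^4$. Outside an event of superpolynomially small probability, each point of $X[0,1]$ is within $\rho$ of one of these points $X_u$, and all of the pieces $X^j$ are traced by time $2$.

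A Brownian motion started within $2\rho$ of $X_u$ then reaches radius $r_{n+2}$ without hitting $X[0,2]$ with probability at most $(1-p)^{n/7}$. The probability that it fails to reach this radius by time $1$ is superpolynomially small.
\end{proof}

\subsection{Twists and bendings}

Let $R(\theta)$ be the rotation by angle $\theta$ in the first two coordinates. Let $\omega:[0,1]\to\R$ be continuous and of bounded variation. For a continuous path $b:[0,1]\to\R^d$ with $b_0=0$, define the \textbf{twist}
\[
(T_\omega b)_t=\int_0^tR(\omega_s)\,db_s:=R(\omega_t)b_t-\int_0^t dR(\omega_s)\,b_s .
\]
The map $T_\omega$ is continuous in the uniform norm. We have $T_\omega T_{\omega'}=T_{\omega+\omega'}$, since this holds on smooth paths. For deterministic $\omega$, the map $T_\omega$ preserves Wiener measure. Integration by parts gives
\begin{equation}\label{eqn-increment}
(T_\omega b)_v-(T_\omega b)_u=R(\omega_u)\Big(b_v-b_u+\int_u^v dR(\omega_s-\omega_u)\,(b_v-b_s)\Big).
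\end{equation}
Let $V(u,v)$ be the total variation of $\omega$ on $[u,v]$ and set $q(\theta)=|(T_{\theta\omega}b)_v-(T_{\theta\omega}b)_u|^2$. If we replace $\omega$ by $\theta\omega$ with $|\theta|\le1$, then for $j\le 2$ the $j$th derivative in $\theta$ of the expression in parentheses in~\eqref{eqn-increment} has norm at most $CV(u,v)^j\op{diam}b[u,v]$. Here $C$ depends only on $V(0,1)$. Therefore
\begin{equation}\label{eqn-derivatives}
|q^{(j)}(\theta)|\le C\,V(u,v)^j\,(\op{diam}b[u,v])^2,\qquad j=1,2,\quad|\theta|\le1 .
\end{equation}

We write $N_\ep(\cdot)$ for the $\ep$-neighborhood of a set.

\begin{lem}\label{lem-volume}
If $F$ is a bending of $A$, then $\op{vol}N_\ep(F(A'))/\op{vol}N_\ep(A')\to1$ as $\ep\to0$, uniformly over bounded non-empty $A'\subset A$.
\end{lem}
\begin{proof}
There is a $\lambda=\lambda(\ep)\downarrow1$ such that on each $\ep$-ball centered in $A$, the map $F$ is $\lambda$-Lipschitz with Jacobian at least $1/\lambda$. Hence
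\[
\op{vol}N_\ep(A')\le\lambda\op{vol}N_{\lambda\ep}(F(A'))\le\lambda^{d+1}\op{vol}N_\ep(F(A')).
\]
The last inequality holds for finite sets by contracting each Voronoi cell toward its center, and in general by approximation. Now apply the same argument to $F^{-1}$.
\end{proof}

\subsection{SLE outer boundaries}
\label{sec-sle}

For positive weights $w_0,\dots,w_n$, imaginary geometry with $\kappa=8/3$~\cite{ig1} provides a law $\mcl N(w_0,\dots,w_n)$ on $n$ simple non-crossing curves from $0$ to $\infty$ in $\ol\HH$, ordered from left to right. The weights are attached to the $n+1$ regions which the curves delimit. We use the following properties.
\begin{itemize}
\item $\mcl N(w_0,w_1)$ is SLE$_{8/3}(w_0-2;w_1-2)$ with force points $0^-$ and $0^+$.
\item Forgetting a curve amounts to adding the two adjacent weights.
\item Given some of the curves, the remaining ones are independent in the different complementary components. In each component they have a law of the same type, with the corresponding weights.
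\item Two curves separated by a total weight of at least $4/3$ meet only at $0$ and $\infty$.
\end{itemize}

We call the closed region between two curves with law $\mcl N(w,2/3,w)$ a \textbf{$w$-chain}, and we call the components of its interior pockets. The \textbf{filling} of a curve $X$ from $0$ to $\infty$ in $\ol\HH$ is the complement of the component of $\C\setminus X$ which contains $-i$. The next proposition collects known results.

\begin{prop}\label{prop-sle}
\begin{enumerate}[$(i)$]
\item The filling of a Brownian excursion from $0$ to $\infty$ in $\HH$ is a $2$-chain.
\item The region between the left and right outer boundaries of a chordal SLE$_6$ is a $2/3$-chain. Given this region, the curve is obtained by concatenating independent SLE$_6(-1;-1)$ curves across the pockets.
\item The set $K$ of the filled backbone is a $4/3$-chain.
\item A curve with law $\mcl N(w_0,w_1)$ a.s.\ misses any given point of $\R\setminus\{0\}$. If $A$ is a compact $\HH$-hull with $0\notin\ol A$, then the laws $\mcl N(w_0,w_1)$ in $\HH$ and in $\HH\setminus A$ are mutually absolutely continuous on curves which avoid $\ol A$.
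\end{enumerate}
\end{prop}

For $(i)$, the filling is a conformal restriction sample with exponent $1$~\cite{lsw-restriction,virag}. One boundary of such a sample is an SLE$_{8/3}(2/3)$, and given it the other is an SLE$_{8/3}(-4/3)$; see~\cite{werner-girsanov} and~\cite[Section 4]{wu}. Assertions $(ii)$ and $(iii)$ are instances of SLE duality and reversibility~\cite{ig1,ig2,ig3}. In particular, the right boundary of SLE$_6(2)$ has law $\mcl N(4/3,2)$ and the left boundary of SLE$_6$ has law $\mcl N(2/3,4/3)$, which gives $(iii)$. Assertion $(iv)$ is from~\cite{ig1}. Its second part holds because flow lines are locally determined by the field, and the two fields have equivalent laws away from $\ol A$.

\section{Proof of the main results}
\label{sec-proofs}

\subsection{Outline of the proof}

We will deduce Theorems~\ref{thm-bm} and~\ref{thm-perc} from a statement about curves which look locally like Brownian motion. Our curves are either defined on a compact interval, or defined on $[0,\infty)$ and tend to infinity. In Section~\ref{sec-perc} they are viewed modulo increasing reparametrization.

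\begin{defn}
A \textbf{Brownian window} of a random curve $X$ consists of an event $E$ and, on $E$, a decomposition of $X$ into three consecutive curves $X^-$, $x+B$, $X^+$. Here $x$ is the terminal point of $X^-$, and $B:[0,\ell]\to\R^d$ starts at $0$ and has deterministic duration $\ell$. Conditionally on $E$, we require that $B_\ell$ has a density, and that the law of $B$ given $(X^-,X^+)$ is absolutely continuous with respect to the Brownian bridge from $0$ to $B_\ell$. The window may depend on extra randomness. We say it is \textbf{present} if $E$ occurs.
\end{defn}

\begin{prop}\label{prop-main}
Let $0<\alpha<\min\{1,2\beta\}$. Suppose $X$ has a countable family of Brownian windows whose middle parts lie in a fixed open set $U$. Suppose that for each $\beta_0<\beta$, a.s.\ some present window contains a set of cut times of $X$ of dimension greater than $\beta_0$. Then $X$ can be coupled with a curve $X'$ of the same law so that the following holds a.s.
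\begin{enumerate}[$(i)$]
\item $X'$ is obtained from $X$ by a non-trivial change of the path $B$ of one window on a compact interval $I\subset(0,\ell)$.
\item $X'=F\circ X$ for a $C^{1,\alpha}$ bending $F$ of the range of $X$ with $\|DF-\op{Id}\|_\infty\le1/2$. The map $F$ is the identity outside a closed ball in $U$ which contains $X(I)$.
\item There is a compact set $S\subset I$ of cut times of $X$ with the following property. On the image of any interval whose interior misses $S$, the maps $F$ and $DF$ agree with a rigid motion and its derivative. This rigid motion is the identity unless the interval is contained in $I$.
\end{enumerate}
\end{prop}

We would like to twist $B$ by a function $\omega$ which varies only on cut times. Such an $\omega$ depends on $B$, so the twist has no obvious reason to preserve null sets. We therefore reveal a noisy record $Y$ of the distances $|B_v-B_u|$ at all scales. The noise is weak enough that $Y$ identifies a large set of cut times at which the past and future are well separated (Lemmas~\ref{lem-near-miss} and~\ref{lem-certificate}). It is strong enough that the conditional law of $B$ given $Y$ is quasi-invariant under all sufficiently regular twists (Lemma~\ref{lem-quasi}).

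We can then choose three twists as functions of $Y$ and resample the corresponding three angles. Fixing the endpoint of $B$ imposes only two constraints, so the resampling is non-trivial (Lemma~\ref{lem-diffuse}). Whitney's extension theorem produces $F$.

The recurrent cases of Theorem~\ref{thm-intersections} are treated in Section~\ref{sec-intersections}. In Section~\ref{sec-perc} we show that the chains of Proposition~\ref{prop-sle} are fillings of curves to which Proposition~\ref{prop-main} applies.

\subsection{Proof of Theorem~\ref{thm-bm}}

Since $\alpha<2\beta$, we can fix $a\in(0,\beta)$ and $\delta>0$ such that
\begin{equation}\label{eqn-parameters}
18\delta<a\qquad\text{and}\qquad(1+\alpha)(1/2+\delta)\le a+1/2-\delta .
\end{equation}
Let $h_k=2^{-k}$ and let $B$ be a standard Brownian motion on $[0,1]$. We call $t\in(0,1)$ \textbf{separating} if, for all large $k$,
\[
|B_v-B_u|>2h_k^{1/2+\delta}\quad\text{whenever}\quad u\le t\le v\ \text{ and }\ h_k/2\le v-u\le2h_k .
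\]

\begin{lem}\label{lem-near-miss}
There is a deterministic $\beta'<\beta$ such that a.s., outside a set of dimension at most $\beta'$, every weak cut time of $B$ is a cut time and is separating.
\end{lem}
\begin{proof}
Fix a small $\ep>0$. We use parameters $g<h\le\ep/4$ and $H$ in two regimes:
\[
\text{(A)}\quad h=h_k\to0,\ \ g=h^{1+2\delta},\ \ H=2h;\qquad\qquad\text{(B)}\quad h\text{ fixed},\ \ g=h_k\to0,\ \ H=1 .
\]
Call $J=[t_0,t_0+g]\subset[2\ep,1-2\ep]$ bad if its interior contains a weak cut time $t$ for which there are $u\le t\le v$ in $[2\ep,1-2\ep]$ with $h/2\le v-u\le H$ and $|B_v-B_u|\le2\sqrt g$. We claim that there is a $c'\in(0,\beta)$, depending only on $d$ and $\delta$, such that in both regimes
\begin{equation}\label{eqn-bad}
\PP[J\text{ is bad}]\le g^{\xi/2+c'+o(1)} .
\end{equation}

Set $r=\sqrt g\log g^{-1}$ and $\rho=r/\sqrt h$, so that $\rho\le g^{\delta/2}$ for small $g$. Extend $B$ to a two-sided path and translate it so that $B_{t_0}=0$. Given $B|_J$, the paths $X^1_s=B_{t_0-s}$ and $X^2_s=B_{t_0+g+s}$ are independent Brownian motions. Let $L=\min\{H,t_0-2\ep\}$. Outside an event of probability $O(g^2)$, we have
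\[
\op{diam}B(J)\le r/4,\qquad|X^1_{4h}-X^2_{4h}|\le\sqrt h\log g^{-1},
\]
and each block $X^1|_{[ih,(i+2)h]}$ with $0\le i\le L/h$ has, after Brownian scaling, the property in Lemma~\ref{lem-hit}. Here we apply that lemma with $m=6/\delta$.

If $J$ is bad, then there are $s_1,s_2\in[0,H]$ with $|X^1_{s_1}-X^2_{s_2}|\le r$ and $s_1+s_2\ge h/2-g$. By time reversal it suffices to treat the case $s_2\ge h/5$. Note that $s_1\le L$. Let $\tau$ be the first time $s\ge h/5$ at which $X^2_s$ is within $r$ of $X^1[0,L]$. Since $J$ contains a weak cut time, the following events occur.
\begin{enumerate}
\item $X^1[0,h/5]\cap X^2[0,h/5]=\emptyset$.
\item $\tau\le H$ and $X^2[\tau,\tau+h]\cap X^1[0,L+2h]=\emptyset$.
\item In regime (A), $X^1[4h,4h+\ep]\cap X^2[4h,4h+\ep]=\emptyset$.
\end{enumerate}
In regime (A) the first two events are determined by the paths up to time $4h$. Given these paths, the third has probability at most $h^{\xi/2+o(1)}$ by Theorem~\ref{thm-lawler}. Given $X^1$ and $X^2|_{[0,\tau]}$, the second event has probability at most $\rho^c$ by Lemma~\ref{lem-hit}. The first has probability at most $\rho^{\xi+o(1)}$. In either regime the product is $g^{\xi/2+o(1)}\rho^c$, which proves~\eqref{eqn-bad}.

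Thus a grid of mesh $g$ has at most $g^{-\beta+c'+o(1)}$ bad intervals in expectation. The times which lie in a bad grid interval for infinitely many $k$ therefore have dimension at most $\beta':=\beta-c'$.

Now let $t\in(0,1)$ be a weak cut time which is not a grid point. If $t$ is not separating, it lies in infinitely many bad intervals of regime (A) once $\ep$ is small. If $t$ is not a cut time, then $B_t=B_s$ for some $s\ne t$, and $s\notin\{0,1\}$ because points are polar. So $t$ lies in infinitely many bad intervals of regime (B) for some rational $\ep$ and $h$.
\end{proof}

We now define the measurements. For $k\ge1$, let $\mcl P_k$ be the set of pairs $(u,v)$ of points of $2^{-\lceil(1+4\delta)k\rceil}\mathbb Z\cap[0,1]$ with $h_k/2\le v-u\le2h_k$. Set
\[
Y_{k,u,v}=|B_v-B_u|^2+\sigma_kG_{k,u,v},\qquad\sigma_k=h_k^{1+3\delta},\qquad(u,v)\in\mcl P_k ,
\]
where the $G_{k,u,v}$ are independent standard Gaussians, independent of $B$. Write $Y$ for the whole family. Let $S_N$ be the set obtained from $[0,1]$ by removing each open interval $(u,v)$ with $(u,v)\in\mcl P_k$, $k\ge N$, and $Y_{k,u,v}<h_k^{1+2\delta}$. The sets $S_N$ are compact, increasing in $N$, and determined by $Y$.

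\begin{lem}\label{lem-certificate}
Almost surely, every separating time belongs to some $S_N$. Moreover, there is a random $N_0$ such that for $N\ge N_0$ and $t\in S_N\cap(0,1)$,
\begin{equation}\label{eqn-separation}
|B_v-B_u|\ge\tfrac12(v-u)^{1/2+\delta}\quad\text{whenever}\quad u\le t\le v\ \text{ and }\ v-u<h_N .
\end{equation}
\end{lem}
\begin{proof}
By Gaussian tail bounds and Borel--Cantelli, there is an $N_0$ such that for $k\ge N_0$ all noise terms of level $k$ have absolute value at most $h_k^{1+2\delta}/10$, and $B$ oscillates by at most $h_k^{1/2+\delta}/10$ on each grid interval of level $k$. The first assertion follows.

For the second, by continuity we may assume $u<t<v$. Choose $k\ge N$ with $h_k/2<v-u\le h_k$, and round $u$ down and $v$ up to the grid. This gives $(u',v')\in\mcl P_k$ with $u'<t<v'$, so $Y_{k,u',v'}\ge h_k^{1+2\delta}$. Hence $|B_v-B_u|\ge(\sqrt{0.9}-0.2)h_k^{1/2+\delta}$.
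\end{proof}

Call $\omega$ \textbf{admissible} if its total variation satisfies $V(u,v)\le C(v-u)^a$ for some $C$ and all $u<v$. Let $\PP_y$ be the conditional law of $B$ given $Y=y$. It is essential in the next lemma that the exceptional set of $y$ does not depend on $\omega$.

\begin{lem}\label{lem-quasi}
For a.e.\ $y$, the following holds for every admissible $\omega$ and every Borel set $A$ of paths. If $\PP_y[T_\omega B\in A]=0$, then $\PP_y[B\in A]=0$.
\end{lem}
\begin{proof}
Let $\mathbb W$ be Wiener measure. By Bayes' rule, the conditional law of $B$ given the measurements of levels at most $n$ is
\[
\PP_y^n(db)=\frac{e^{-\mcl H_n(b)}}{\mcl Z_n}\,\mathbb W(db),\qquad\mcl H_n(b)=\sum_{k\le n}\sum_{(u,v)\in\mcl P_k}\frac{(y_{k,u,v}-|b_v-b_u|^2)^2}{2\sigma_k^2},
\]
where $\mcl Z_n$ is a normalizing constant. By martingale convergence, $\PP_y^n\to\PP_y$ weakly for a.e.\ $y$.

Let $\mcl A_{M,n}(y)$ be the set of paths $b$ whose $(1/2-\delta)$-H\"older constant is at most $M$ and which satisfy
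\[
\big|y_{k,u,v}-|b_v-b_u|^2\big|\le M\sigma_kh_k^{-\delta}\qquad\text{for all }k\le n,\ (u,v)\in\mcl P_k .
\]
The events $E_M=\{B\in\mcl A_{M,n}(Y)\text{ for all }n\}$ increase to an event of probability one. Applying martingale convergence to $E_M$ gives, for a.e.\ $y$ and all integers $M$,
\begin{equation}\label{eqn-good}
\limsup_{n\to\infty}\PP_y^n[\mcl A_{M,n}(y)^c]\le\ep_M(y):=\PP[E_M^c\mid Y=y],\qquad\lim_{M\to\infty}\ep_M(y)=0 .
\end{equation}
Fix $y$ with these properties, and then fix an admissible $\omega$.

Let $b\in\mcl A_{M,n}(y)$ and $(u,v)\in\mcl P_k$ with $k\le n$. With $q$ as in~\eqref{eqn-derivatives}, this pair contributes
\[
\frac{(q(1)-q(0))^2+(q(-1)-q(0))^2-2(y_{k,u,v}-q(0))(q(1)+q(-1)-2q(0))}{2\sigma_k^2}
\]
to $\mcl H_n(T_\omega b)+\mcl H_n(T_{-\omega}b)-2\mcl H_n(b)$. By~\eqref{eqn-derivatives}, the contribution is at most $Ch_k^{-10\delta}V(u,v)^2$, where $C$ depends only on $M$ and $\omega$. Each time lies in at most $Ch_k^{-8\delta}$ of the intervals of level $k$, so
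\[
\sum_{\mcl P_k}V(u,v)^2\le Ch_k^a\sum_{\mcl P_k}V(u,v)\le Ch_k^{a-8\delta} .
\]
Since $a>18\delta$, we can sum over $k$ to get a constant $C_M$, independent of $n$, such that
\[
\mcl H_n(T_\omega b)+\mcl H_n(T_{-\omega}b)-2\mcl H_n(b)\le2C_M\qquad\text{for }b\in\mcl A_{M,n}(y).
\]

Let $f$ be a continuous function on paths with values in $[0,1]$. By Cauchy--Schwarz and the invariance of $\mathbb W$ under $T_{\pm\omega}$,
\[
\int_{\mcl A_{M,n}(y)}f\,d\PP_y^n\le\frac{e^{C_M}}{\mcl Z_n}\int f\,e^{-\frac12\mcl H_n\circ T_{-\omega}}\,e^{-\frac12\mcl H_n\circ T_\omega}\,d\mathbb W\le e^{C_M}\Big(\int f\circ T_\omega\,d\PP_y^n\Big)^{1/2}.
\]
Sending $n\to\infty$ and using~\eqref{eqn-good}, we obtain
\[
\int f\,d\PP_y\le\ep_M(y)+e^{C_M}\Big(\int f\circ T_\omega\,d\PP_y\Big)^{1/2}.
\]
This extends to $f=\mathbf 1_A$ by approximation in $L^1$ of the sum of $\PP_y$ and its image under $T_\omega$. Now send $M\to\infty$.
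\end{proof}

Fix $N$ and a compact interval $I\subset(0,1)$ with rational endpoints. On the event
\[
E_{N,I}=\{\dim(S_N\cap I)>a\},
\]
Frostman's lemma gives a probability measure $\nu$ on $S_N\cap I$ with $\nu[u,v]\le C(v-u)^a$. We choose $\nu$ as a measurable function of $Y$. Fix Lipschitz functions $\psi_1,\psi_2,\psi_3$ with disjoint supports in $(0,1)$, each equal to $1$ on some interval. For $\theta\in\R^3$ define
\[
\omega^\theta_t=\sum_{i=1}^3\theta_i\,\psi_i(\nu[0,t]),\qquad T^\theta=T_{\omega^\theta}.
\]
Each $\omega^\theta$ is admissible, vanishes outside $I$, and is locally constant off $S_N\cap I$.

As a function of $Y$, choose rationals $p_i<q_i$ such that $\omega^\theta\equiv\theta_i$ on $[p_i,q_i]$ for all $\theta$. Let $\vartheta_i\in[0,2\pi)$ be the argument of the projection of $B_{q_i}-B_{p_i}$ to the first two coordinates, which is a.s.\ non-zero. Applying $T^\theta$ adds $\theta$ to $\vartheta=(\vartheta_1,\vartheta_2,\vartheta_3)$ modulo $2\pi$. Set $\wh B=T^{-\vartheta}B$, so that $B=T^\vartheta\wh B$.

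We will use the following elementary fact. The conditional law of a random path $B$ given a random variable $Z$ a.s.\ has no atoms if and only if $\PP[B=f(Z)]=0$ for every measurable $f$. (For the ``if'' direction, let $f$ select a largest atom.)

\begin{lem}\label{lem-diffuse}
Let $B$ be the path of a Brownian window with event $E$ and duration $1$, and define $Y$ and $\wh B$ as above using independent noise. For every measurable $f$,
\[
\PP\big[E\cap E_{N,I}\cap\{B=f(X^-,X^+,Y,\wh B)\}\big]=0 .
\]
\end{lem}
\begin{proof}
First suppose that $B$ is a standard Brownian motion, and condition on $Y=y$ for a typical $y$ in $E_{N,I}$. Let $A$ be a Borel set of paths such that, in the coordinates $(\wh B,\vartheta)$, every $\vartheta$-section of $A$ is Lebesgue-null. An orbit $\{T^\theta b\}_{\theta\in\R^3}$ meets only countably many sections, so $\{\theta:T^\theta b\in A\}$ is Lebesgue-null for each $b$. By Fubini's theorem, $\PP_y[T^\theta B\in A]=0$ for some $\theta$. Lemma~\ref{lem-quasi} then gives $\PP_y[B\in A]=0$. It follows that the conditional law of $\vartheta$ given $(Y,\wh B)$ is absolutely continuous.

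We have $B_1=\Phi(\vartheta)$, where $\Phi(\theta)=(T^\theta\wh B)_1$. The map $\Phi$ is real analytic from $\R^3$ to an affine plane. Outside a closed null set its rank is constant and at most $2$. By the constant rank theorem and Fubini's theorem, $\Phi$ is not injective on any set of positive measure. So on $E_{N,I}$, the conditional law of $B$ given $(B_1,Y,\wh B)$ has no atoms.

Consequently, for Lebesgue-a.e.\ $x$ the Brownian bridge from $0$ to $x$ has the following property: for every $f$, the event $E_{N,I}\cap\{B=f(Y,\wh B)\}$ is null. This property passes to absolutely continuous laws. The lemma follows by conditioning on $(X^-,X^+)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
We define measurements for each window, after scaling it to have duration $1$. The law of its path $B$ is absolutely continuous with respect to Wiener measure, so Lemmas~\ref{lem-near-miss} and~\ref{lem-certificate} apply.

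\medskip\noindent\emph{Step 1: where to bend.}
Choose a present window in which the cut times of $X$ have dimension greater than $\max\{a,\beta'\}$. By the two lemmas, there is an $N\ge N_0$ such that the cut times of $X$ in $S_N$ have dimension greater than $a$. Since dimension is countably stable, one of these times $t_0\in(0,1)$ is such that $S_N$ has dimension greater than $a$ in every neighborhood of $t_0$.

Let $I^+\subset(0,1)$ be an open interval around $t_0$ of length less than $h_N$. The point $X_{t_0}$ is visited only once. So we can choose a compact rational interval $I\subset I^+$, with $t_0$ in its interior, such that $X(I)$ is not visited at times outside $I^+$. We take $I$ so small that $X(I)$ lies in the interior of a closed ball in $U$. Then $E_{N,I}$ occurs. Put $S=S_N\cap I$.

There is a $c_0>0$ such that
\begin{equation}\label{eqn-far}
|X_v-X_u|\ge c_0\quad\text{if $[u,v]$ meets $S$ and is not contained in $I^+$.}
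\end{equation}
Indeed, suppose that $u$ precedes $I^+$. Then $v$ belongs to $I$ or comes after $t_0$. The corresponding parts of the curve are disjoint closed sets, one of which is compact. The case when $v$ comes after $I^+$ is the same. By~\eqref{eqn-separation} and~\eqref{eqn-far}, every point of $S$ is a cut time of $X$.

\medskip\noindent\emph{Step 2: from a twist to a bending.}
Suppose that $|\theta|\le1$ and $(T^\theta B)_1=B_1$. Then $T^\theta B=B$ outside $I$. Let $X'$ be obtained from $X$ by replacing $B$ with $T^\theta B$, and extend $\omega=\omega^\theta$ by zero. We claim that for all $u<v$,
\begin{equation}\label{eqn-whitney}
\begin{split}
\|R(\omega_v)-R(\omega_u)\|&\le C|\theta|\,|X_v-X_u|^\alpha,\\
|X'_v-X'_u-R(\omega_u)(X_v-X_u)|&\le C|\theta|\,|X_v-X_u|^{1+\alpha},
\end{split}
\end{equation}
where $C$ is random but does not depend on $\theta$.

If $[u,v]$ misses $S$, both left sides vanish. If $[u,v]$ meets $S$ and is not contained in $I^+$, use~\eqref{eqn-far} and the uniform bounds $X'-X=O(|\theta|)$ and $\omega=O(|\theta|)$. In the remaining case, by~\eqref{eqn-increment} and the H\"older continuity of $B$, the left sides are at most $C|\theta|(v-u)^a$ and $C|\theta|(v-u)^{a+1/2-\delta}$. Then~\eqref{eqn-whitney} follows from~\eqref{eqn-separation} and~\eqref{eqn-parameters}.

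By~\eqref{eqn-whitney} and Whitney's extension theorem~\cite[Chapter VI, Theorem 4]{stein}, there is a map $G:\R^d\to\R^d$ of $C^{1,\alpha}$ norm $O(|\theta|)$ such that
\[
G(X_t)=X'_t-X_t\quad\text{and}\quad DG(X_t)=R(\omega_t)-\op{Id}\qquad\text{for all }t .
\]
Both right sides vanish for $t\notin I$. So these identities still hold after we multiply $G$ by a smooth cutoff which equals $1$ near $X(I)$ and is supported in the ball from Step 1. There is a random $\theta_0\in(0,1)$ such that $\|DG\|_\infty\le1/2$ whenever $|\theta|\le\theta_0$. In that case $F(x)=x+G(x)$ is a diffeomorphism which satisfies $(ii)$ and $(iii)$.

\medskip\noindent\emph{Step 3: resampling.}
Make all of the above choices measurably, and let $Q$ be a dyadic cube of diameter less than $\theta_0$ which contains $\vartheta$. Let $\mcl J$ record the index of the window together with $N$, $I$, and $Q$. Set
\[
Z=(\mcl J,X^-,X^+,Y,\wh B).
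\]
Since $\mcl J$ takes countably many values, Lemma~\ref{lem-diffuse} shows that $\PP[B=f(Z)]=0$ for every $f$. Hence the conditional law of $B$ given $Z$ has no atoms.

Let $B'$ be a conditionally independent sample from this law, and let $X'$ be obtained by inserting $B'$ in place of $B$. Then $X'$ has the same law as $X$, and $B'\ne B$ a.s. The two paths share the value of $Z$, so $B'_1=B_1$ and $B'=T^{\vartheta'}\wh B$ for some $\vartheta'\in Q$. Thus $B'=T^\theta B$ with $|\theta|=|\vartheta'-\vartheta|\le\theta_0$, and Step 2 applies.
\end{proof}

\begin{lem}\label{lem-infinite}
The cut times of a Brownian motion $[0,\infty)\to\R^3$ a.s.\ have dimension at least $\beta$. For $d=2$, the same is true of a Brownian excursion from $0$ to $\infty$ in $\HH$.
\end{lem}
\begin{proof}
Brownian scaling is ergodic for both processes, so the dimension is a.s.\ constant. It suffices to show that it exceeds any given $\beta_0<\beta$ with positive probability. By Theorem~\ref{thm-lawler} and Lemma~\ref{lem-near-miss}, the cut times of $B|_{[0,1]}$ a.s.\ have dimension $\beta$.

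For $d=3$, choose $s<1$ such that the cut times of $B|_{[0,1]}$ in $[0,s]$ have dimension greater than $\beta_0$. The compact set $B[0,s]$ does not contain $B_1$. Its complement is connected, because it has zero two-dimensional Hausdorff measure. So $B[1,\infty)$ avoids it with positive conditional probability, and then these times are cut times of the whole path.

For $d=2$, each cut time of $B|_{[0,1]}$ in $(0,1)$ is a cut time of a complete excursion of $B|_{[0,1]}$ into a disk with rational center and radius. There are countably many such excursions, so one of them has a set of cut times of dimension greater than $\beta_0$. This property therefore has positive mass under the excursion measure of a disk. That measure is a mixture of conformal images of the half-plane excursion, and the associated time changes are locally bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bm}]
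On $[0,1]$, the whole path is a Brownian window, and its cut times have dimension $\beta$. On $[0,\infty)$, use the windows $B|_{[0,n]}$ and Lemma~\ref{lem-infinite}. In both cases Proposition~\ref{prop-main} gives the coupling. Since $S$ consists of cut times, $F$ acts rigidly on each bead.
\end{proof}

\begin{remark}\label{rem-sharp}
Let $d=2$ and $\alpha>3/4$. Then a $C^{1,\alpha}$ bending $F$ of $B[0,1]$ which is rigid on each bead is rigid on all of $B[0,1]$. Indeed, $DF$ is constant on each bead. Outside the countably many beads, the path consists of images of weak cut times, which form a set of dimension at most $2\beta=3/4$. So $DF(B[0,1])$ is a connected set of dimension less than $1$, and hence is a single rotation $R$. The same argument shows that $F(x)-Rx$ is constant on $B[0,1]$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm-intersections}}
\label{sec-intersections}

For $d\ge4$ the set $\Sigma$ is a.s.\ the diagonal. For $d=3$, the two paths of Theorem~\ref{thm-bm} have the same set $\Sigma$ because $F$ is injective, and they are not related by an isometry. It remains to show that $\Sigma$ determines all distances $|B_s-B_t|$ when $d\le2$.

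Let $I$ and $J$ be non-degenerate compact intervals with rational endpoints. Let $\tau_0=\max(I\cup J)$, and let $\tau_{n+1}$ be the first time after $\tau_n+1$ at which $B$ is in $B(I)$. These times are finite by recurrence. For rational $\ep\in(0,1)$, let $p(\ep)$ be the upper density of the set of $n$ for which $B$ visits $B(J)$ during $[\tau_n,\tau_n+\ep]$. This quantity is determined by $\Sigma$.

Let $\pi_\ep(x)$ be the probability that an independent Brownian motion started at $x$ hits $B(J)$ by time $\ep$. The strong Markov property and the law of large numbers for bounded martingale differences give
\[
\inf_{x\in B(I)}\pi_\ep(x)\le p(\ep)\le\sup_{x\in B(I)}\pi_\ep(x).
\]
Let $D^-$ and $D^+$ be the least and greatest distances between a point of $B(I)$ and a point of $B(J)$. Uniformly in $x\in B(I)$,
\[
\exp\Big(-\frac{(D^+)^2+o(1)}{2\ep}\Big)\le\pi_\ep(x)\le\exp\Big(-\frac{(D^-)^2+o(1)}{2\ep}\Big).
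\]
The upper bound is the Gaussian tail estimate. For the lower bound, fix $z\in B(J)$ and require the Brownian motion to be within $\ep$ of $z$ at time $\ep-\ep^{3/2}$. With conditional probability tending to $1$, in the remaining time it passes through $z$ (if $d=1$) or makes a small loop around $z$ (if $d=2$). In either case it hits the non-degenerate connected set $B(J)$.

Hence $\limsup_{\ep\to0}\sqrt{-2\ep\log p(\ep)}$ lies in $[D^-,D^+]$. Shrinking $I$ to $s$ and $J$ to $t$ recovers $|B_s-B_t|$. \qed

\subsection{Proof of Theorem~\ref{thm-perc}}
\label{sec-perc}

Let $d=2$ and $w\in\{2/3,4/3\}$. We first realize a $w$-chain as the filling of a conformal image of a Brownian excursion.

\begin{lem}\label{lem-chain-curve}
There is a random curve $X$ from $0$ to $\infty$ in $\ol\HH$ whose filling is a $w$-chain and which satisfies the hypotheses of Proposition~\ref{prop-main} with $U=\HH$.
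\end{lem}
\begin{proof}
Sample $(\zeta_L,\gamma_L,\gamma_R,\zeta_R)$ from $\mcl N(2-w,w,2/3,w,2-w)$. The two middle curves bound a $2$-chain. By Proposition~\ref{prop-sle}$(i)$ we can take this chain to be the filling of a Brownian excursion $X^0$, with $\zeta=(\zeta_L,\zeta_R)$ conditionally independent of $X^0$ given the chain. Given $X^0$, the curves $\zeta_L$ and $\zeta_R$ are then independent. They have laws $\mcl N(2-w,w)$ and $\mcl N(w,2-w)$ in the domains to the left and right of the chain.

Since $2w+2/3\ge4/3$, the region $D$ between $\zeta_L$ and $\zeta_R$ is a Jordan domain. Let $\phi:D\to\HH$ be a conformal map, determined by $\zeta$, which fixes $0$ and $\infty$. Given $\zeta$, the pair $(\phi(\gamma_L),\phi(\gamma_R))$ has law $\mcl N(w,2/3,w)$. So the filling of $X=\phi\circ X^0$ is a $w$-chain.

We next construct the windows. Fix a rational $p>0$ and an open disk $O$ with rational center and radius such that $\ol O\subset\HH$. Let $p'$ be the first time after $p$ at which $X^0\notin O$, and set
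\[
\mcl X=\big(X^0|_{[0,p]},\,X^0_{p'+\cdot}\big),\qquad E'=\{X^0_p\in O,\ (\zeta_L\cup\zeta_R)\cap\ol O=\emptyset\}.
\]
On $E'$ we have $\ol O\subset D$. The two components of $\HH\setminus(X^0\cup\ol O)$ adjacent to $\R$ are determined by $\mcl X$. So by Proposition~\ref{prop-sle}$(iv)$, the conditional law of $\zeta$ given $X^0$, restricted to $E'$, is absolutely continuous with respect to a law which depends only on $\mcl X$. By Bayes' rule, on $E'$ the conditional law of $X^0|_{[p,p']}$ given $(\mcl X,\zeta)$ is absolutely continuous with respect to its conditional law given $\mcl X$. The latter is Brownian motion from $X^0_p$ conditioned to leave $O$ at $X^0_{p'}$.

The map $\phi$ is fixed by the conditioning. After the usual time change, the conditional law of $\phi\circ X^0|_{[p,p']}$ is therefore absolutely continuous with respect to Brownian motion in $\phi(O)$ conditioned on its exit point. Fix a rational $\ell>0$. On the event that this last process lives longer than $\ell$, its position at time $\ell$ has a density. Given its path after time $\ell$, its initial piece is a Brownian bridge conditioned to stay in $\phi(O)$. Hence the first $\ell$ units of time of $\phi\circ X^0|_{[p,p']}$ form a Brownian window of $X$, present when $E'$ occurs and the duration exceeds $\ell$.

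Finally, let $\beta_0<\beta$. By Lemma~\ref{lem-infinite} we can choose $t_0>0$, as a function of $X^0$, such that the cut times of $X^0$ have dimension greater than $\beta_0$ in every neighborhood of $t_0$. By Proposition~\ref{prop-sle}$(iv)$, a.s.\ neither $\zeta_L$ nor $\zeta_R$ passes through $X^0_{t_0}$. So one of our countably many windows is present and contains $t_0$ in its interior. The curves $X$ and $X^0$ have the same cut times, and the time change is bi-Lipschitz in the window.
\end{proof}

\begin{lem}\label{lem-chain}
For $\alpha\in(0,3/4)$ there is a coupling of two $w$-chains such that a.s.\ $K'\ne K$ and $K'=F(K)$. Here $F$ is a $C^{1,\alpha}$ bending of $K$ which is rigid on each pocket and equals the identity outside a compact subset of $\HH$.
\end{lem}
\begin{proof}
Apply Proposition~\ref{prop-main} to the curve of Lemma~\ref{lem-chain-curve}. This gives $X'=F_0\circ X$, an interval $I$, and a set $S$. Let $K$ and $K'$ be the fillings of $X$ and $X'$. We must modify $F_0$ on the components of $K\setminus X$, which we call holes.

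Let $O$ be a hole, $z\in O$, and $s\in S$. In the Riemann sphere, the continua $A_1=X[0,s]$ and $A_2=X[s,\infty]$ meet only at $X_s$, and their union separates $z$ from $-i$. By Janiszewski's theorem one of them, say $A_j$, separates $z$ from $-i$. The set $A_{3-j}\setminus\{X_s\}$ is connected, misses $A_j$, and contains $0$ or $\infty$. So it lies in the complementary component of $A_j$ which contains $-i$, and hence $\partial O\subset A_j$.

Thus the times at which $X$ visits $\partial O$ lie on one side of each point of $S$. By Proposition~\ref{prop-main}$(iii)$, there is a rigid motion $g_O$ with $F_0=g_O$ and $DF_0=Dg_O$ on $\partial O$.

Define $F=g_O$ on each hole $O$, and $F=F_0$ elsewhere. For $z\in O$,
\[
|F_0(z)-g_O(z)|\le C\op{dist}(z,\partial O)^{1+\alpha},\qquad\|DF_0(z)-Dg_O\|\le C\op{dist}(z,\partial O)^\alpha ,
\]
with $C$ independent of $O$. Hence $F$ is $C^{1,\alpha}$, and $DF=DF_0$ off the holes. Every value of $DF$ is a value of $DF_0$, so $\|DF-\op{Id}\|_\infty\le1/2$ and $F$ is a diffeomorphism. If $g_O$ is not the identity then $\partial O\subset X(I)$, so $F$ is the identity outside the same ball as $F_0$. It follows that $F$ is a bending of $K$ with $F(K)=K'$. On a pocket, $F$ is holomorphic with $|F'|=1$, so it is a rigid motion there.

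Suppose that $K'=K$. Then $F$ permutes the pockets which meet the ball, preserving their order along the chain and their diameters. Only finitely many of them have diameter above a given threshold, so $F$ maps each pocket to itself. It also fixes the first and last points of each pocket, so it is the identity on each pocket. The pockets are dense in $K$, so $F$ is the identity on $K$. This contradicts Proposition~\ref{prop-main}$(i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-perc}]
For $(i)$, take $w=2/3$ in Lemma~\ref{lem-chain}. Given the coupling, sample an independent SLE$_6(-1;-1)$ across each pocket of $K$. By Proposition~\ref{prop-sle}$(ii)$, their concatenation $\eta$ is a chordal SLE$_6$. The map $F$ takes the pockets of $K$, with their endpoints and in order, to those of $K'$ by rigid motions. So given the coupling, $\eta'=F\circ\eta$ is the concatenation of independent SLE$_6(-1;-1)$ curves across the pockets of $K'$. Hence $\eta'$ is also a chordal SLE$_6$. The ranges differ because $K\ne K'$.

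For $(ii)$, take $w=4/3$ and use Proposition~\ref{prop-sle}$(iii)$. The same argument applies, with a CLE$_6$ in each pocket.
\end{proof}

\end{document}
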